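\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\vbl}{\operatorname{vbl}}
\newcommand{\Good}{\operatorname{Good}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Inf}{\operatorname{Inf}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\poly}{\operatorname{poly}}

\title{Sampling Semirandom $k$-SAT Solutions up to the Local Lemma Threshold}
\author{Claude}
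\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study counting and sampling for $k$-SAT formulas with an arbitrary hypergraph and random literal signs. Suppose that each clause meets at most $D$ others. With worst-case signs, both problems become NP-hard at $D\asymp2^{k/2}$. With independent fair signs, we prove that for every fixed $D$ satisfying the Lov\'asz condition
\[
e\,2^{-k}(D+1)\le1
\]
both can be solved approximately in polynomial time, with high probability. The constant $e$ is asymptotically optimal, because beyond it solutions need not exist. If each clause has only $h$ bits of entropy in its signs, we show that the threshold is $D=2^{(k+h)/2}$, up to a factor $O(\sqrt k)$. Both algorithms apply to general constraints.

Within a constant factor of the Lov\'asz condition we give an exact sampler with linear expected running time. It extends to random $k$-SAT at density $c\,2^k/k^2$, where it takes expected time $\poly(k,\alpha+1)\,n$. This improves the approximate sampler of He, Li, and Yang, which takes time $n^{2+\eta}$ at density $2^k/k^{16}$.
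\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A constraint satisfaction problem (CSP) poses three questions: whether solutions exist, whether one can be found, and whether they can be counted and sampled. Suppose that a random assignment violates each constraint with probability at most $p$, and that each constraint shares variables with at most $D$ others. The Lov\'asz local lemma~\cite{EL75} guarantees a solution when
\begin{equation}\label{eq:lll}
ep(D+1)\le1,
\end{equation}
and the algorithm of Moser and Tardos~\cite{MT10} finds one. For $k$-SAT, where $p=2^{-k}$, Gebauer, Szab\'o, and Tardos~\cite{GST16} showed that \eqref{eq:lll} is asymptotically optimal: there are unsatisfiable formulas with $D\le(1/e+o_k(1))2^k$.

Counting and sampling have a much lower threshold. Bez\'akov\'a, Galanis, Goldberg, Guo, and \v Stefankovi\v c~\cite{BGGGS19} proved NP-hardness once $pD^2$ exceeds a constant. On the algorithmic side, the line of work begun by Moitra~\cite{Moi19} and by Guo, Jerrum, and Liu~\cite{GJL19} reached this scale in 2026. Liu, Wang, Yin, Zhang, and Zhou~\cite{LWYZZ26} count and sample whenever $4ep(D+1)^2\le1$, and asymmetric versions appear in~\cite{Ach26,JMP26}. So the worst-case threshold for $k$-SAT is $D\asymp2^{k/2}$, the square root of the existence threshold.

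Random formulas avoid this barrier. In the formula $\Phi(k,n,m)$, with $m=\lfloor\alpha n\rfloor$ clauses, a typical clause meets about $k^2\alpha$ others. After~\cite{GGGY21,CGGGHMM24,HWY23}, Chen, Lonkar, Wang, Yang, and Yin~\cite{CLWYY25} reached density $\alpha=2^k/\poly(k)$ in time $(n/\eps)^{\poly(k,\alpha)}$. He, Li, and Yang~\cite{HLY26} then obtained an approximate sampler with running time $\widetilde O(\poly(k,\alpha+1)n^{2+\eta})$, where $\eta\le2^{16-k}$, for $\alpha\le2^k/k^{16}$.

These two analyses use the expansion of the random hypergraph, which the hard instances lack. It has been unclear whether expansion is needed, and what the best running time is. A natural test is the semirandom model studied for refutation in~\cite{Fei07,GKM22}: an adversary chooses the hypergraph, and only the signs are random.
\begin{quote}\itshape
How much randomness does it take to close the gap between existence and sampling, and how fast can one then sample?
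\end{quote}

\subsection{Our results}

Random signs alone close the gap. We state this for general constraints. There are $n$ variables with a product distribution $\nu$, and $m$ constraints, each on at most $k$ variables. Constraint $c$ is violated on the event $B_c$. Let $Z$ be the probability that no constraint is violated, and let $\mu$ be $\nu$ conditioned on this event.

\begin{definition}
Let $0<p\le s\le1$. A CSP is \emph{$(p,s)$-random} if its scopes are fixed and the events $B_c$ are drawn independently, in such a way that $\nu(B_c)\le p$ always and $\Pr[\sigma\in B_c]\le s$ for every fixed assignment $\sigma$.
\end{definition}

A $k$-CNF formula with fair random signs is $(2^{-k},2^{-k})$-random. If the sign vectors of the clauses are independent with min-entropy at least $h$, it is $(2^{-k},2^{-h})$-random. The case $s=1$ is the worst case.

\begin{theorem}[The Lov\'asz threshold]\label{thm:sharp}
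Consider a $(p,p)$-random CSP with $D\ge1$ and $ep(D+1)\le1$. Given $\eps,\delta\in(0,1/2)$, a randomized algorithm with expected running time
\[
\bigl((n+m)/(\eps\delta)\bigr)^{O(\log(2D))}
\]
has the following guarantees, with probability at least $1-\delta$ over the constraints. It outputs a sample within total variation distance $\eps$ of $\mu$. With probability at least $3/4$ it also outputs an estimate of $Z$ within a factor $1\pm\eps$.
\end{theorem}

For $k$-SAT this covers every hypergraph with $D\le2^k/e-1$. The constant cannot be improved. Take many disjoint copies of the hypergraph of the unsatisfiable formula of~\cite{GST16}. With high probability some copy receives the unsatisfiable signs. Thus, in the semirandom model, the existence and sampling thresholds in $D$ agree up to a factor $1+o_k(1)$.

The second theorem locates the threshold at every level of randomness.

\begin{theorem}[Partial randomness]\label{thm:entropy}
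\leavevmode
\begin{enumerate}
\item[(a)] The conclusion of Theorem~\ref{thm:sharp} holds, with exponent $O(D^2)$, for every $(p,s)$-random CSP with $D\ge1$ and
$k\,p\,s\,D^2\le10^{-4}$.
\item[(b)] There is an absolute constant $C$ with the following property. Let $k,h$ be even with $0\le h\le k-2$. Consider $k$-CNF formulas with $D\le C2^{(k+h)/2}$ in which $h$ designated literals of each clause have fair random signs and the others are positive. Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm, on all such families, estimates $Z$ within a factor $2$ with probability $2/3$, or samples with expected total variation error $1/4$.
\end{enumerate}
\end{theorem}

So each bit of sign entropy multiplies the threshold by $\sqrt2$. For example, flipping each literal of an arbitrary formula with probability $\rho\le1/2$ makes it tractable up to $D=(2/(1-\rho))^{k/2}/(100\sqrt k)$. For every fixed $\rho>0$ this is exponentially beyond the worst-case barrier.

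The third theorem concerns running time. As in~\cite{HLY26}, the $km$ literals of $\Phi(k,n,m)$ are independent and uniform.

\begin{theorem}[Exact sampling in linear time]\label{thm:linear}
There are absolute constants $c_0>0$ and $k_0$ such that the following hold for $k\ge k_0$.
\begin{enumerate}
\item[(a)] On every $k$-uniform hypergraph with $1\le D\le c_02^k$, and for every choice of signs, our algorithm outputs an exactly uniform solution. Its expected running time, averaged over fair random signs, is $O(n)+\poly(k,D)\,m$.
\item[(b)] Let $\alpha\le c_02^k/k^2$ and $\delta>0$. With probability at least $1-\delta-o_n(1)$ over $\Phi(k,n,\lfloor\alpha n\rfloor)$, our algorithm outputs an exactly uniform solution in expected time $\poly(k,\alpha+1)\,n/\delta$.
\end{enumerate}
Both polynomials have universal degree.
\end{theorem}

\begin{remark}
Three gaps remain. The exponents in Theorems~\ref{thm:sharp} and~\ref{thm:entropy}(a) depend on $D$. The two parts of Theorem~\ref{thm:entropy} differ by a factor $O(\sqrt k)$ in $D$. The density in Theorem~\ref{thm:linear}(b) is a factor of order $k\log k$ below the clustering scale $2^k\ln k/k$.
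\end{remark}

\subsection{Technique overview}

All our samplers insert one constraint at a time, as in~\cite{WY24,LWYZZ26}. He, Li, and Yang~\cite{HLY26} average over signs to control large connected sets of clauses, and use expansion for small ones. On an arbitrary hypergraph this division fails. Some regions receive worst-case signs, and their cluster expansion need not converge there. We instead use recursions that are valid for all signs and that spend the randomness of each constraint at most once along a branch.

\subsubsection*{A recursion along paths.}
We bound the effect of an insertion by the effects of inserting the neighboring constraints, after pinning the variables of the first. This produces a sum over paths rather than trees. Averaging the constraints in path order replaces the local lemma bound $ep$ by the typical value $p$. The contraction rate is then $2(e^{1/e}-1)<0.9$.

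\subsubsection*{Disjoint violations and random connectors.}
For partial randomness we combine two estimates. Disjoint constraints cost $p$ each, as in the $2$-trees of~\cite{Alo91,LWYZZ26}. The constraints that connect them cost $s$ each. There can be many connectors, so inclusion--exclusion over them has too much mass. We center each connector at its own violation probability $p_b$. The resulting damping factor $1-p_b$ pays for its side terms.

\subsubsection*{From decay to sampling.}
In both regimes the algorithm is a single-site Metropolis chain on nearly satisfying assignments. The passage from a local decomposition to a Dirichlet-form bound is a variant of the bounded-degree sampler of Jain, Mizgerd, and Pham~\cite{JMP26}.

\subsubsection*{An exact sampler with bounded steps.}
The use of exact insertion and deletion transports driven by Bernoulli factories comes from~\cite{LWYZZ26}. Their construction, and its adaptation in~\cite{HLY26}, needs the entire expansion at a constraint to have small mass. We expand only a bounded amount of mass per step. Each step then costs a constant factor whatever the signs are, and the total cost is a sum over branches that can be averaged directly.

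\subsection{Organization}
Section~\ref{sec:prelim} collects tools, and Section~\ref{sec:structure} treats the structure of random formulas. Section~\ref{sec:decay} proves the two decay estimates. Section~\ref{sec:exact} constructs the exact sampler. Section~\ref{sec:together} derives the algorithmic theorems, and Appendix~\ref{sec:hard} proves the hardness result. Theorems~\ref{thm:sharp} and~\ref{thm:entropy} do not use Sections~\ref{sec:structure} and~\ref{sec:exact}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}
Domains are finite, and $\nu$ has full support on the assignment space $\Omega$. The constraint set is $\C$, and $\vbl(c)$ is the scope of $c$. A constraint \emph{meets} a set of variables if its scope intersects that set. In the dependency graph, $N(c)$ is the set of neighbors of $c$, and $N[S]$ is the closed neighborhood of $S$. A set of variables is \emph{connected} if it is connected in the primal graph, which joins variables that occur in a common constraint.

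For $F\subseteq\C$, let $\Good(F)$ be the event that $F$ is satisfied and $\one_F$ its indicator. Put $Z_F=\nu(\one_F)$ and $\mu_F=\nu(\cdot\mid\Good(F))$. We write $F+a$ and $F-a$ for adding and removing one constraint. For a measure $\mu$, the integral of $\phi$ is $\mu(\phi)$, and $\phi\cdot\mu$ is the measure with density $\phi$. The function $\nu_W\phi$ is $\phi$ averaged over the variables in $W$.

For a partial assignment $\tau$, the function $\phi^\tau$ is $\phi$ with $\tau$ substituted. We put $Z_F^\tau=\nu(\one_F^\tau)$, and $\mu_F^\tau$ is $\mu_F$ conditioned on $\tau$. The union of two partial assignments is $\tau\pi$. The symbol $\E$ averages over the random constraints.

Testing a constraint, sampling a variable, arithmetic, and flipping a coin of known bias have unit cost.

\subsection{Lov\'asz local lemma}
\begin{lemma}[\cite{EL75,HSS11}]\label{lem:lll}
Assume \eqref{eq:lll} and put $x=ep\le1/(D+1)$. For $H\subseteq\C$ and $c\notin H$ we have $Z_H>0$ and $\mu_H(B_c)\le x$. Hence $Z_{H\setminus K}\le(1-x)^{-|K|}Z_H$ for every $K$.
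\end{lemma}

Since $(1-x)^{-(D+1)}\le4$, it follows that
\begin{equation}\label{eq:ratio}
Z_{H\setminus N[S]}\le4^{|S|}Z_H.
\end{equation}
At most $(eD)^{i-1}$ connected sets of $i$ constraints contain a given constraint~\cite[Lemma 2.1]{BCKL13}.

\subsection{The Efron--Stein inequality}
We use it in the following form~\cite[Theorem 3.1]{BLM13}:
\begin{equation}\label{eq:es}
\nu_W\bigl((\phi-\nu_W\phi)^2\bigr)\le\sum_{v\in W}\nu_W\bigl((\phi-\nu_{\{v\}}\phi)^2\bigr).
\end{equation}

\subsection{Bernoulli factories}
A \emph{$y$-coin} returns $1$ with probability $y$, independently on each call.

\begin{lemma}[Huber~\cite{Hub16}]\label{lem:huber}
Fix $C>1$ and $\epsilon\in(0,1)$. Given a $y$-coin with unknown $y$ satisfying $Cy\le1-\epsilon$, one can simulate a $Cy$-coin exactly, using at most $9.5C/\epsilon$ calls in expectation.
\end{lemma}

We need this only for a few fixed values of $C$ and $\epsilon$, for which the remaining work is $O(1)$ in expectation.

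\begin{corollary}\label{cor:coins}
Let $f\in[0,1]$. With $O(1)$ expected calls, a $\frac{13+f}{26}$-coin yields a $\frac{1+f}3$-coin. If $f\ge0.9$, a $\frac{1+f}3$-coin likewise yields an $\frac f2$-coin and a $\frac1{2f}$-coin.
\end{corollary}
\begin{proof}
For the first claim, complement, multiply by $13/7$, complement, and multiply by $14/3$. For the second, complementing gives $\frac{2-f}3$. Multiplying by $3/2$ and complementing gives $f/2$. Multiplying instead by $2$ gives a $y$-coin with $y=\frac43(1-f/2)<3/4$. Draw $i\ge0$ with probability $\frac14(\frac34)^i$ and require $i$ successes of the $y$-coin. This succeeds with probability $1/(2f)$.
\end{proof}

\section{Structural Properties of Random SAT Formulae}\label{sec:structure}

Consider a partition of the variables of a $k$-CNF formula into \emph{units}. A unit is either a single \emph{good} variable or a \emph{block}. A clause contained in a block is a \emph{core} clause. Let $I(U)$ be the number of clauses that meet $U$.

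\begin{condition}[Nice hypergraph]\label{cond:nice}
A hypergraph with such a partition is \emph{nice}, with an integer parameter $D\ge1$ and a number $Y_a\ge0$ for each clause $a$, if the following hold.
\begin{enumerate}
\item[(N1)] Every non-core clause has at least $k-12$ distinct good variables, and shares good variables with at most $D$ other clauses.
\item[(N2)] Every block is connected. If it contains $j$ core clauses, then for all signs a uniform assignment satisfies them with probability at least $(1-2^{4-k})^j$.
\item[(N3)] Let $U\supseteq\vbl(a)$ be a connected union of units whose good variables are covered by $t\ge1$ clauses. Then $I(U)\le2Dt+7kY_a$.
\end{enumerate}
\end{condition}

A $k$-uniform hypergraph of dependency degree at most $D$ is nice with no blocks and $Y_a=0$. We now treat $\Phi(k,n,m)$, for large $k$ and $\alpha\le2^k/(3k^2)$. Put
\[
d=\lceil\max\{km/n,k^5\}\rceil,\qquad D=3kd,
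\]
so that $ekd\le2^k$. Let $\deg(v)$ be the number of occurrences of $v$.

\subsection{Estimate for incident clauses}
\begin{lemma}\label{lem:degree}
For a clause $a$, let $Y_a$ be the least $y\ge0$ such that
\[
\sum_{v\in U'}\deg(v)\le2d|U'|+4k|U|+y
\]
for all connected $U\supseteq\vbl(a)$ and all $U'\subseteq U$. Then $\Pr[Y_a>y]\le e^{-y}$.
\end{lemma}
\begin{proof}
Take $a$ together with one clause for each edge of a spanning tree of $U$. This gives a connected set $S\ni a$ of $t\le|U|$ clauses that covers $U$. A fresh clause meets a given clause with probability at most $k^2/n$. By Cayley's formula, the expected number of connected sets of size $t$ containing $a$ is therefore at most
\[
\binom m{t-1}t^{t-2}(k^2/n)^{t-1}\le(ekd)^{t-1}.
\]
Given the clauses of $S$, there are at most $2^{kt}$ choices of $U'$. The number $X$ of occurrences of $U'$ in the other clauses is binomial with mean at most $d|U'|$, so $\E e^X\le e^{2d|U'|}$. The stated inequality can fail only if $X>2d|U'|+3kt+y$. Its failure probability is thus at most $e^{-y}\sum_{t\ge1}(4^ke^{-3k})^t\le e^{-y}$.
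\end{proof}

\subsection{High-degree separation}
We use the core construction of~\cite{GGGY21,HWY23,HLY26} with a lower degree cutoff. A variable is \emph{high} if $\deg(v)\ge3d$. Start by declaring the high variables bad. While some clause has at least nine distinct bad variables and a variable that is not bad, \emph{absorb} it by declaring all its variables bad. The blocks are the connected components of the final bad set, and the other variables are good. This takes time $O(n+km)$.

\begin{lemma}[{\cite[Lemma 3.1]{HLY26}}]\label{lem:expansion}
For $k\ge30$ and $\alpha\le2^k$, with high probability every set $S$ of at most $r_0=\lfloor e^{-k}n\rfloor$ clauses contains at least $(k-4)|S|$ distinct variables.
\end{lemma}

The range of $|S|$ in~\cite{HLY26} is larger than the one stated here.

\begin{proposition}\label{prop:nice}
With high probability over the variable occurrences, $\Phi(k,n,m)$ is nice with the above $D$ and $Y_a$.
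\end{proposition}
\begin{proof}
A variable is high with probability at most $e^{(e-1)d-3d}\le e^{-d}$. Changing one occurrence changes the number of high variables by at most one. By the bounded differences inequality, there are at most $r_0$ high variables with high probability. Assume this and the event of Lemma~\ref{lem:expansion}.

A non-core clause has at least $k-4$ distinct variables, of which at most eight are bad. Good variables have degree below $3d$. This gives (N1).

Consider a block with $h$ high variables. Each absorbed clause lies in one block. The first $t\le r_0$ absorbed clauses of this block contain at most $h+(k-9)t$ variables. Expansion gives $5t\le h\le r_0$, so the process stops before $t=r_0$. The block therefore has at most $(k-4)h/5$ variables. By expansion again, it contains fewer than $r_0$ core clauses. Hall's theorem now gives each core clause $k-4$ private variables. These satisfy their clauses independently, each with probability at least $1-2^{4-k}$. This gives (N2).

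Let $U$ be as in (N3), and let $U'$ be its set of high variables. Lemma~\ref{lem:degree} gives $d|U'|\le4k|U|+Y_a$. The bound on block sizes gives $|U|\le kt+k|U'|$. As $d\ge8k^2$, we obtain $|U|\le2kt+2kY_a/d$. Applying Lemma~\ref{lem:degree} to all of $U$ yields $I(U)\le3d|U|+Y_a\le2Dt+7kY_a$.
\end{proof}

\section{Correlation Decay for Random Constraints}\label{sec:decay}

Fix $F\subseteq\C$ and $a\notin F$. We show that $\mu_F$ and $\mu_{F+a}$ nearly agree on test functions that are insensitive to local changes near $a$.

\begin{definition}
A pair $(G,W)$ with $G\subseteq F$ is \emph{$r$-admissible} if no constraint of $G$ meets the variable set $W$, and $F\setminus G\subseteq N[S]$ for some connected $S\ni a$ with $|S|\le r$. A function $g:\Omega\to[0,1]$ is \emph{$(r,\ell)$-flat} if $\mu_G(|g-\nu_Wg|)\le\ell$ for every $r$-admissible pair.
\end{definition}

\begin{proposition}\label{prop:decay}
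Let $t\ge1$. In the setting of Theorem~\ref{thm:sharp}, put $r=t$ and $M=8D$. In the setting of Theorem~\ref{thm:entropy}(a), put $r=(D+1)(t+1)$ and $M=e^{CD^2}$, for a suitable absolute constant $C$. There is a random variable $R\ge0$, determined by the constraints, with $\E R\le0.9^t$, such that every $(r,\ell)$-flat $g$ satisfies
\[
|\mu_F(g)-\mu_{F+a}(g)|\le R+M^t\ell.
\]
\end{proposition}

\subsection{The Lov\'asz threshold}

Let $b\notin H$, and let $\tau$ be an assignment to a set $\Lambda$. Define
\[
\Delta(H,b,\tau)=Z^\tau_{H+b}\,\bigl|\mu^\tau_{H+b}(g)-\mu^\tau_H(g)\bigr|,
\]
with value zero if $Z_{H+b}^\tau=0$. Let $c_1,\dots,c_i$ be the neighbors of $b$ in $H$, and put
\[
G=H\setminus N(b),\qquad H_j=G+c_1+\dots+c_{j-1},\qquad W=\vbl(b)\setminus\Lambda.
\]
Put $z=\mu_H^\tau(B_b)$, or $z=0$ if $Z_H^\tau=0$. For an assignment $\pi$ to $W$, put $\omega(\tau\pi)=|z-\one_{B_b}(\tau\pi)|\le1$.

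\begin{lemma}\label{lem:path}
We have
\[
\Delta(H,b,\tau)\le\sum_\pi\nu(\pi)\,\omega(\tau\pi)\sum_{j=1}^i\Delta(H_j,c_j,\tau\pi)+\nu\bigl(\one_G|g-\nu_Wg|\bigm|\tau\bigr).
\]
\end{lemma}
\begin{proof}
Assume $Z_H^\tau>0$. Then $\Delta(H,b,\tau)=|\nu(\one_H(z-\one_{B_b})g\mid\tau)|$. This is unchanged when a constant is subtracted from $g$. Subtract $\mu_G^\tau(g)$ and condition on $\pi$ to get
\[
\Delta(H,b,\tau)\le\sum_\pi\nu(\pi)\,\omega(\tau\pi)\,Z_H^{\tau\pi}\bigl|\mu_H^{\tau\pi}(g)-\mu_G^\tau(g)\bigr|.
\]
Telescoping over $j$, and using $Z_H^{\tau\pi}\le Z_{H_j+c_j}^{\tau\pi}$, gives
\[
Z_H^{\tau\pi}\bigl|\mu_H^{\tau\pi}(g)-\mu_G^{\tau\pi}(g)\bigr|\le\sum_j\Delta(H_j,c_j,\tau\pi).
\]
No constraint of $G$ meets $W$, so
\[
Z_G^{\tau\pi}\bigl(\mu_G^{\tau\pi}(g)-\mu_G^\tau(g)\bigr)=\nu\bigl(\one_G(g-\nu_Wg)\bigm|\tau\pi\bigr).
\]
The triangle inequality and $Z_H^{\tau\pi}\le Z_G^{\tau\pi}$ finish the proof.
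\end{proof}

Define the remainders
\[
R_0(H,b,\tau)=Z_{H+b}^\tau,\qquad
R_t(H,b,\tau)=\sum_\pi\nu(\pi)\,\omega(\tau\pi)\sum_jR_{t-1}(H_j,c_j,\tau\pi).
\]
They depend only on the constraints in $H+b$.

\begin{lemma}\label{lem:contract}
For all $H,b,\Lambda$, we have $\E\bigl[\sum_\tau\nu(\tau)R_t(H,b,\tau)/Z_{H+b}\bigr]\le0.9^t$.
\end{lemma}
\begin{proof}
The case $t=0$ is an equality. Put $y=p/(1-x)$. By \eqref{eq:lll}, $y\le1/(eD)$. We use one fact repeatedly: if a probability measure $\mu'$ does not depend on $B_c$, then the average of $\mu'(B_c)$ over $B_c$ is at most $p$.

First average over $B_b$. The terms $R_{t-1}(H_j,c_j,\tau\pi)$ do not depend on it. We have $\omega\le z+\one_{B_b}$, whose average is at most $2p$ for each $\tau\pi$. Also $1/Z_{H+b}\le1/((1-x)Z_H)$. The expectation is therefore at most
\[
2y\sum_{j=1}^i\E\Bigl[\sum_{\tau,\pi}\nu(\tau\pi)R_{t-1}(H_j,c_j,\tau\pi)/Z_H\Bigr].
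\]
In the $j$th term, the numerator does not depend on $c_{j+1},\dots,c_i$. For any $H'$ and $c\notin H'$, Lemma~\ref{lem:lll} gives
\[
\frac{Z_{H'}}{Z_{H'+c}}=\frac1{1-\mu_{H'}(B_c)}\le1+\frac{\mu_{H'}(B_c)}{1-x},
\]
whose average over $B_c$ is at most $1+y$. Averaging over $c_i,\dots,c_{j+1}$ in this order replaces $1/Z_H$ by at most $(1+y)^{i-j}/Z_{H_j+c_j}$. By induction, the total is at most $0.9^{t-1}$ times
\[
2y\sum_{j=0}^{D-1}(1+y)^j=2\bigl((1+y)^D-1\bigr)\le2(e^{1/e}-1)<0.9.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}, first case]
Apply Lemma~\ref{lem:path} to depth $t$, starting from $(F,a,\emptyset)$. At depth $t$ use $\Delta\le R_0$. Each expanded node corresponds to a path $S$ of at most $t$ constraints starting at $a$, and its pair $(G,W)$ is $t$-admissible. There are at most $tD^{t-1}\le(2D)^t$ such nodes. Since $\omega\le1$, the last term of Lemma~\ref{lem:path} at one node contributes at most $Z_G\ell$ after averaging over $\tau$. By \eqref{eq:ratio}, this is at most $4^tZ_{F+a}\ell$. Divide by $Z_{F+a}$, take $R=R_t(F,a,\emptyset)/Z_{F+a}$, and apply Lemma~\ref{lem:contract}.
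\end{proof}

\subsection{Partial randomness}

Assume now that $kpsD^2\le10^{-4}$, and put $\kappa=320psD$. Then $pD\le0.01$, so \eqref{eq:lll} holds and
\begin{equation}\label{eq:numbers}
Z_{H\setminus K}\le e^{3p|K|}Z_H,\qquad e^{11pD+2\kappa kD}\le2,\qquad e^{30pD}-1\le40pD.
\end{equation}

\subsubsection{Cleaning}
A \emph{state} $(G,L,\Lambda)$ consists of disjoint constraint sets $G,L$ and a variable set $\Lambda$. We call $L$ the \emph{list}. Variables outside $\Lambda$ are \emph{free}. The \emph{rivals} of $b\in L$ are the other members of $L$ that share a free variable with $b$. We call $b$ \emph{crowded} if it has more than $1/(8s)$ rivals. A state is \emph{clean} if no member of $L$ is crowded and no member of $G$ meets $\Lambda$. Its potential is
\[
\Pi=\sum_{b\in L}\bigl(1+|\vbl(b)\setminus\Lambda|\bigr).
\]

To clean a state, repeat the following, breaking ties in a fixed order. If some $b\in L$ is crowded, add $\vbl(b)$ to $\Lambda$. Otherwise take $c\in G$ meeting $\Lambda$, remove it from $G$, and branch:
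\begin{itemize}
\item \emph{discard} $c$; or
\item \emph{select} $c$, add $\vbl(c)$ to $\Lambda$, and move its neighbors in $G$ to $L$.
\end{itemize}
The procedure depends only on the scopes. Each leaf is determined by its set $T$ of selected constraints, and carries a clean state $(G_T,L_T,\Lambda_T)$ with potential $\Pi_T$. Put $E_T=\bigcap_{c\in T}B_c$. The members of $T$ have disjoint scopes, so $\nu(E_T)\le p^{|T|}$. Expanding the factor $1-\one_{B_c}$ at each branching gives
\begin{equation}\label{eq:clean}
\one_G\one_L=\sum_T(-1)^{|T|}\one_{E_T}\one_{G_T}\one_{L_T}.
\end{equation}

\begin{lemma}\label{lem:cleaning}
If initially $u$ members of $G$ meet $\Lambda$, then
\[
\sum_T(2p)^{|T|}e^{11p|G\setminus G_T|+\kappa\Pi_T}\le e^{15pu+\kappa\Pi}.
\]
\end{lemma}
\begin{proof}
Use induction from the leaves, where equality holds. Write $\Psi=15pu+\kappa\Pi$. A crowded step raises $u$ by at most $D$ and lowers $\Pi$ by at least $1/(8s)$, so it does not increase $\Psi$. A discard lowers $u$ by one. A selection lowers $u$ by at least one, removes at most $D+1$ members of $G$, and raises $\Pi$ by at most $2kD$. By \eqref{eq:numbers}, the two branches contribute at most
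\[
e^{\Psi-15p}\bigl(e^{11p}+2p\,e^{11p(D+1)+2\kappa kD}\bigr)\le e^{\Psi-4p}(1+4p)\le e^\Psi.\qedhere
\]
\end{proof}

\subsubsection{The covariance recursion}
We bound two kinds of quantities. For $c\notin H$, and for a clean state with an assignment $\tau$ to $\Lambda$, put
\[
\Inf(H,c)=|\mu_{H+c}(g)-\mu_H(g)|,\qquad \Gamma(G,L,\tau)=|\Cov_{\mu_G}(g,\one_L^\tau)|.
\]
Trivially $\Inf(H,c)\le\mu_H(B_c)\le3p$ and $\Gamma\le1$.

Suppose that no member of $G$ meets $\Lambda$. Let $\chi$, with $|\chi|\le1$, be a function of a set $W$ of free variables. Clean the state $(G,L,\Lambda\cup W)$, possibly after first moving some members of $G$ to $L$. Put $W_T=\Lambda_T\setminus\Lambda$. By \eqref{eq:clean},
\[
\Cov_{\mu_G}(g,\chi\one_L^\tau)=\sum_T(-1)^{|T|}\frac{Z_{G_T}}{Z_G}\,\mu_{G_T}\Bigl(\bigl(g-\mu_G(g)\bigr)\chi\one_{E_T}\one_{L_T}^\tau\Bigr).
\]
Under $\mu_{G_T}$ the variables in $W_T$ have law $\nu$ and are independent of the rest. So the term of leaf $T$ is at most
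\begin{equation}\label{eq:trivial}
e^{3p|G\setminus G_T|}\,\nu(|\chi|\one_{E_T})
\end{equation}
in absolute value. For a finer bound, write
\[
g-\mu_G(g)=(g-\nu_{W_T}g)+\bigl(\nu_{W_T}g-\mu_{G_T}(g)\bigr)+\bigl(\mu_{G_T}(g)-\mu_G(g)\bigr).
\]
This bounds the same term by $e^{3p|G\setminus G_T|}$ times
\begin{equation}\label{eq:split}
\begin{aligned}
\mu_{G_T}(|g-\nu_{W_T}g|)&+\Bigl|\sum_\pi\nu(\pi)\,(\chi\one_{E_T})(\pi)\Cov_{\mu_{G_T}}(g,\one_{L_T}^{\tau\pi})\Bigr|\\
&+\nu(|\chi|\one_{E_T})\sum_{c\in G\setminus G_T}\Inf(H_c,c).
\end{aligned}
\end{equation}
Here $\pi$ ranges over assignments to $W_T$, and the sets $H_c$ arise from adding the members of $G\setminus G_T$ to $G_T$ one at a time. We call the three summands the \emph{local}, \emph{middle}, and \emph{restart} terms. The middle term is at most $\sum_\pi\nu(\pi)\,|\chi\one_{E_T}|(\pi)\,\Gamma(G_T,L_T,\tau\pi)$. We apply this expansion in two ways.

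\emph{Roots.} We have $\Inf(H,c)\le2|\Cov_{\mu_H}(g,\one_{B_c})|$. Expand with $\chi=\one_{B_c}$, starting the cleaning from $(H\setminus N(c),H\cap N(c),\vbl(c))$.

\emph{Clean states.} If $L$ is empty, then $\Gamma=0$. Otherwise take the first $b\in L$, with rivals $c_1,\dots,c_i$. Put
\[
p_b=\nu(B_b\mid\tau),\qquad L_j=L\setminus\{b,c_1,\dots,c_j\},\qquad \chi_0=p_b-\one_{B_b}^\tau,\qquad\chi_j=-\chi_0\one_{B_{c_j}}^\tau\quad(j\ge1).
\]
Then
\begin{equation}\label{eq:damp}
\one_L^\tau=(1-p_b)\one_{L-b}^\tau+\chi_0\one_{L_i}^\tau+\sum_{j=1}^i\chi_j\one_{L_j}^\tau.
\end{equation}
The first term contributes $(1-p_b)\Gamma(G,L-b,\tau)$, and this state is clean. Expand each other term, with $W$ the free variables of $b$, or of $b$ and $c_j$. In these expansions the starting state has no crowded constraint, has $u\le2D$, and has potential $\Pi'\le\Pi-1$. Its leaf $T=\emptyset$ is reached by $u$ discards and nothing else. For $\chi_0$ the middle term at this leaf \emph{vanishes}, because $\nu(\chi_0)=0$ and no member of $L_i$ meets $W$.

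Run this recursion with an integer budget $t$. If $t<0$, use the trivial bounds $3p$ and $1$. If $t\ge0$, the first term of \eqref{eq:damp} keeps budget $t$. A leaf with $|T|>t$ is bounded by \eqref{eq:trivial}. Any other leaf is bounded by \eqref{eq:split}, and its middle and restart terms receive budget $t-1-|T|$. Let $R_t(H,c)$ and $R_t(G,L,\tau)$ be the resulting bounds with all local terms omitted. They do not depend on $g$. They depend only on the constraints in $H+c$ and $G\cup L$, respectively.

\begin{lemma}\label{lem:damped}
We have $\E R_t(H,c)\le8p\,2^{-t}$. For each fixed $\tau$, we have $\E R_t(G,L,\tau)\le2^{-t}e^{\kappa\Pi}$.
\end{lemma}
\begin{proof}
Both claims are clear for $t<0$. We use induction on $t$, and then on $|L|$.

In each expansion there is a number $\bar\chi$ such that $\nu(|\chi|\one_{E_T})$ has expectation at most $\bar\chi p^{|T|}$, even conditionally on all constraints of $G$. For a root we take $\bar\chi=p$, since $c$ is disjoint from the members of $T$. For $\chi_0$ and $\chi_j$ we take $\bar\chi=2s$ and $\bar\chi=2s^2$. Indeed, these numbers bound $\E|\chi|$ at every point, and $b,c_j\notin G$.

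The remainders in the restart term depend only on $G$. The remainder in the middle term depends only on $G_T\cup L_T$, so it is independent of $\chi\one_{E_T}$. By induction, leaf $T$ contributes in expectation at most
\begin{equation}\label{eq:leaf}
2^{1-t}\bar\chi\,(2p)^{|T|}e^{3p|G\setminus G_T|}\bigl(e^{\kappa\Pi_T}+8p|G\setminus G_T|\bigr)
\le2^{1-t}\bar\chi\,(2p)^{|T|}e^{11p|G\setminus G_T|+\kappa\Pi_T}.
\end{equation}
The same bound covers \eqref{eq:trivial} when $|T|>t$.

For a root, at most $D$ constraints are moved at the start. The starting state has $u=0$ and $\Pi\le2kD$. Lemma~\ref{lem:cleaning} and \eqref{eq:numbers} give
\[
\E R_t(H,c)\le2\cdot2^{1-t}p\,e^{11pD+2\kappa kD}\le8p\,2^{-t}.
\]

For a clean state, put $\bar p=\E p_b$ and $Q=2^{-t}e^{\kappa(\Pi-1)}$. There are three contributions.
\begin{enumerate}
\item The first term of \eqref{eq:damp} contributes at most $(1-\bar p)Q$, since $R_t(G,L-b,\tau)$ is independent of $B_b$.
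\item Consider the middle terms at $T=\emptyset$. The one for $\chi_0$ vanishes. For $j\ge1$, averaging first over $B_{c_j}$ gives $\E\nu(|\chi_j|)\le s\,\E\nu(|\chi_0|)\le2s\bar p$. Also $e^{3pu}\le2$, and each child remainder has mean at most $2Q$. There are at most $1/(8s)$ rivals, so these terms contribute at most $\bar pQ$ in total.
\item Consider everything else in one expansion. The restart term at $T=\emptyset$ contributes at most
\[
2^{1-t}\bar\chi\,8pu\,e^{3pu}\le2^{1-t}\bar\chi\bigl(e^{11pu+\kappa\Pi'}-e^{\kappa\Pi'}\bigr).
\]
Add \eqref{eq:leaf} over $T\ne\emptyset$ and apply Lemma~\ref{lem:cleaning}. The sum is at most
\[
2^{1-t}\bar\chi\,e^{\kappa\Pi'}(e^{15pu}-1)\le80pD\,\bar\chi\,Q.
\]
The numbers $\bar\chi$ of all the expansions add up to at most $4s$. So the total is at most $\kappa Q$.
\end{enumerate}
Altogether, $\E R_t(G,L,\tau)\le(1+\kappa)Q\le2^{-t}e^{\kappa\Pi}$.
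\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}, second case]
Start from $\Inf(F,a)$ and take $R=R_t(F,a)$. By Lemma~\ref{lem:damped}, $\E R\le0.9^t$. It remains to bound the local terms.

Consider a branch of the recursion that ends in a local term. Every root and every selected constraint uses one unit of budget, so there are at most $t+1$ of them. Each adds at most $D$ constraints to the list. Let $S$ consist of the roots, the selected constraints, and the constraints that were ever in a list. Then $|S|\le r$. Throughout the branch, $\Lambda$ is covered by the scopes of $S$, and every constraint removed from $G$ lies in $N[S]$. Each new member of $S$ is equal or adjacent to an earlier one, so $S$ is connected. Hence $(G_T,W_T)$ is $r$-admissible, and the local term is at most $\ell$.

Along such a branch there are $O(D^2t)$ removals from $G$ or from a list. Its choices are the term of \eqref{eq:damp}, discard or select, and the summand of \eqref{eq:split}. Written in unary, they take $O(1)$ bits per removal. We do not count the assignments $\pi$, which are only averaged over. There are thus $e^{O(D^2t)}$ branches, and each has coefficient at most $2^{t+1}e^{O(pD^2t)}$. The local terms therefore sum to at most $M^t\ell$.
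\end{proof}

\section{Exact Sampler for Nice Hypergraphs}\label{sec:exact}

Fix a nice hypergraph and the signs of all literals on blocks. Treat each block as one variable, distributed uniformly on the solutions of its core clauses. Let $\nu$ be the resulting product measure on units, and let $\C$ be the set of non-core clauses. Then $\mu_\C$ is uniform on the solutions of the formula.

Put $p_*=2^{12-k}$ and assume $p_*D\le c_1$, where $c_1$ is a sufficiently small absolute constant. By (N1), Lemma~\ref{lem:lll} applies with $p_*$ after conditioning on the blocks. Averaging over the blocks gives
\begin{equation}\label{eq:marginal}
\mu_G(B_c)\le ep_*\qquad(G\subseteq\C,\ c\in\C\setminus G).
\end{equation}

\subsection{Requests and their terms}
A \emph{request} $q=(G,L,\tau)$ consists of a clause set $G$, an ordered list $L$ of other clauses, and an assignment $\tau$ to a set $\Lambda$ of units that no clause of $G$ meets. Units outside $\Lambda$ are \emph{free}. Let $A_q$ be the event with indicator $\one_L^\tau$, and put $f_q=\mu_G(A_q)$.

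For $b\in L$, let $W_b$ be its set of free units, and let $K_b$ be the set of clauses of $G$ that meet $W_b$. Put $w_b=0$ if $\tau$ makes a good literal of $b$ true. Otherwise put $w_b=2^{-i}$, where $i$ is the number of free good variables of $b$. Thus $\nu(B_b\mid\tau)\le w_b$.

For nonempty $L$ we write
\begin{equation}\label{eq:terms}
\one_{A_q}=\iota_q+\sum_j\epsilon_j\one_{E_j},\qquad \iota_q\in\{0,1\},\quad\epsilon_j\in\{+1,-1\}.
\end{equation}
Each \emph{term} $j$ has a weight $w_j$, a set $W_j$ of free units, a set $P_j$ of assignments to $W_j$, a list $L_j$, and a clause set $K_j\subseteq G$. The event $E_j$ says that the values on $W_j$ lie in $P_j$ and that $L_j$ is satisfied, with $\tau$ substituted. If $W_j$ is empty, $P_j$ consists of the empty assignment. The terms are chosen as follows.
\begin{itemize}
\item Suppose $|K_b|>2D$ for some $b\in L$. By (N1), more than $D$ clauses of $K_b$ meet a free block of $b$. Let $K$ be the first $D$ of them. Use $\iota_q=0$ and one \emph{release} term, with sign $+$, weight $1$, $W_j=\emptyset$, $L_j=L$, and $K_j=K$.
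\item Otherwise let $L_0$ be the shortest prefix of $L$ with total weight at least $1$, or $L_0=L$ if there is none. Each $b\in L_0$ gives a \emph{trigger} term, with sign $-$ and data $w_b,W_b,K_b$. Its set $P_b$ consists of the assignments $\pi$ for which $\tau\pi$ violates $b$. Its list consists of the clauses after $b$ in $L$. If $L_0=L$, put $\iota_q=1$. If not, put $\iota_q=0$ and add a \emph{drop} term, with sign $+$, weight $1$, $W_j=K_j=\emptyset$, and $L_j=L\setminus L_0$.
\end{itemize}
Identity \eqref{eq:terms} follows by classifying assignments by the last violated clause of $L$. The weights sum to at most $3$, and events $E_j$ of the same sign are disjoint.

Put $G_j=G\setminus K_j$. The \emph{children} of term $j$ are the requests
\[
q_j^0=(G_j,K_j,\tau),\qquad q_j^\pi=(G_j,L_jK_j,\tau\pi)\quad(\pi\in P_j),
\]
where $L_jK_j$ is the concatenation. Write $A_j^0,A_j^\pi$ and $f_j^0,f_j^\pi$ for their events and probabilities. Each child has a lexicographically smaller pair $(|G|,|L|)$. Since $|K_j|\le2D$, \eqref{eq:marginal} gives $f_j^0=Z_G/Z_{G_j}\ge0.9$.

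We have $\mu_G=\one_{A_j^0}\cdot\mu_{G_j}/f_j^0$, and no clause of $G_j$ meets $W_j$. Let $E_j^\pi$ be the part of $E_j$ on which $W_j$ has value $\pi$. Then
\begin{equation}\label{eq:overwrite}
\one_{E_j^\pi}\cdot\mu_G\quad\longleftrightarrow\quad\frac{\nu(\pi)}{f_j^0}\,\one_{A_j^\pi}\cdot\mu_{G_j}.
\end{equation}
Resampling $W_j$ from $\nu$ sends the left measure to the right one. Overwriting $W_j$ by $\pi$ sends it back.

\subsection{Coins, tilts, and transports}
Put $\vartheta=1/16$. For each request we construct a $\frac{1+f_q}3$-coin, called $\mathsf{Coin}(q)$. We also construct Markov kernels $\mathsf T_q^+,\mathsf T_q^-$ on $\Good(G)$ such that
\begin{equation}\label{eq:tilt}
\mu_G\mathsf T_q^{\epsilon}=\bigl(1+\epsilon\vartheta(\one_{A_q}-f_q)\bigr)\cdot\mu_G.
\end{equation}
These objects yield four transports.

\begin{definition}[Transports]
A transport has a sign $\epsilon$ and a rate $\psi$ from the table below. It repeats the following round on the current assignment $X$. With probability $1/2$, apply $\mathsf T_q^\epsilon$. With probability $\vartheta\psi/2$, stop and return $X$. Otherwise do nothing.
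\[
\begin{array}{l|cccc}
&\epsilon&\psi&\text{input measure}&\text{output measure}\\\hline
\mathsf{Enforce}&+&\one_{A_q}(X)&f_q\,\mu_G&\one_{A_q}\cdot\mu_G\\
\mathsf{Forget}&-&f_q&\one_{A_q}\cdot\mu_G&f_q\,\mu_G\\
\mathsf{Reset}_1&-&1+f_q&(1+\one_{A_q})\cdot\mu_G&(1+f_q)\mu_G\\
\mathsf{Reset}_2&+&2-f_q&(2-\one_{A_q})\cdot\mu_G&(2-f_q)\mu_G
\end{array}
\]
The first two are used only when $f_q\ge0.9$. The stopping coins come from $\mathsf{Coin}(q)$ and Corollary~\ref{cor:coins}.
\end{definition}

\begin{lemma}\label{lem:transport}
Each transport terminates almost surely and sends its input measure to its output measure. Summed over all rounds, the measure passed to $\mathsf T_q^\epsilon$ is at most $\mu_G/\vartheta$. The normalized input needs $O(1)$ rounds in expectation.
\end{lemma}
\begin{proof}
Let $\mathsf Q$ be the substochastic kernel of a round that does not stop, and put $\mathfrak m=2\mu_G/\vartheta$. By \eqref{eq:tilt},
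\[
\mathfrak m-\mathfrak m\mathsf Q=\bigl(\psi-\epsilon(\one_{A_q}-f_q)\bigr)\cdot\mu_G.
\]
In each row this is the input measure, say $\zeta$. Hence $\sum_{i\ge0}\zeta\mathsf Q^i\le\mathfrak m$. This gives termination and the two bounds. The returned measure is at most $(\vartheta\psi/2)\cdot\mathfrak m=\psi\cdot\mu_G$. Both have the same total mass as $\zeta$, so they are equal.
\end{proof}

We now construct the coin and the kernels recursively. If $L$ is empty, use a $2/3$-coin and identity kernels. Otherwise both use the following subroutine.

\begin{definition}[Drawing a child]
$\mathsf{Draw}(q)$ chooses term $j$ with probability $w_j/3$. For a trigger term $b$, it sets each free good variable of $b$ so that its first occurrence is false, samples the free blocks of $b$, and keeps the resulting $\pi$ if $\pi\in P_b$. For other terms $\pi$ is empty. It then flips a $1/(2f_j^0)$-coin, obtained from $\mathsf{Coin}(q_j^0)$. If everything succeeds it returns $(j,\pi)$, and otherwise it returns nothing.
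\end{definition}

Thus $(j,\pi)$ is returned with probability $\nu(\pi)/(6f_j^0)$.

\begin{definition}[The coin]
Call $\mathsf{Draw}(q)$. If it returns $(j,\pi)$, put $J=\iota_q+6\epsilon_j(3\,\mathsf{Coin}(q_j^\pi)-1)$. Otherwise put $J=\iota_q$. Then flip a coin of bias $(13+J)/26$. Apply the first factory of Corollary~\ref{cor:coins} to independent runs of this procedure.
\end{definition}

We have $|J|\le13$. By \eqref{eq:terms} and \eqref{eq:overwrite}, $J$ has mean $f_q$. So $\mathsf{Coin}(q)$ has the required bias.

\begin{definition}[The kernels]
For $\mathsf T_q^\epsilon$, call term $j$ \emph{adding} if $\epsilon_j=\epsilon$, and \emph{removing} otherwise. On input $X$, perform at most one of the following two moves.
\begin{enumerate}
\item With probability $12\vartheta$, call $\mathsf{Draw}(q)$. If it returns $(j,\pi)$, flip a fair coin.
\begin{itemize}
\item If $j$ is adding, apply $\mathsf{Forget}(q_j^0)$. If the coin shows heads and now $X\in A_j^\pi$, overwrite $W_j$ by $\pi$ and return. Otherwise apply $\mathsf{Reset}_2(q_j^\pi)$ and then $\mathsf{Enforce}(q_j^0)$.
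\item If $j$ is removing and the coin shows heads, apply $\mathsf{Forget}(q_j^0)$, $\mathsf{Reset}_1(q_j^\pi)$, and $\mathsf{Enforce}(q_j^0)$.
\end{itemize}
\item With probability $\vartheta$, check whether $X\in E_j^\pi$ for a removing term $j$ and some $\pi$. If so, resample $W_j$, and apply $\mathsf{Reset}_1(q_j^\pi)$ and $\mathsf{Enforce}(q_j^0)$.
\end{enumerate}
In all other cases $X$ is unchanged.
\end{definition}

\begin{lemma}\label{lem:kernel}
These kernels satisfy \eqref{eq:tilt}. When $X\sim\mu_G$, every call to a child transport receives, in total, a multiple of its input measure.
\end{lemma}
\begin{proof}
Fix $(j,\pi)$ and put $\lambda=\vartheta\nu(\pi)/f_j^0$. In move (1), this pair is chosen with each side of the fair coin with probability $\lambda$, independently of $X$.

Suppose that $j$ is adding. The move takes away $2\lambda\mu_G$, which $\mathsf{Forget}$ turns into $2\lambda\mu_{G_j}$. By \eqref{eq:overwrite}, the overwritten part becomes $\vartheta\one_{E_j^\pi}\cdot\mu_G$. The rest is $\lambda(2-\one_{A_j^\pi})\cdot\mu_{G_j}$, and it comes back as $\lambda(2-f_j^\pi)\mu_G$. The net change is
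\[
\vartheta\one_{E_j^\pi}\cdot\mu_G-\lambda f_j^\pi\mu_G=\vartheta\bigl(\one_{E_j^\pi}-\mu_G(E_j^\pi)\bigr)\cdot\mu_G.
\]

Suppose that $j$ is removing. The two moves take away $\lambda\mu_G$ and $\vartheta\one_{E_j^\pi}\cdot\mu_G$. Together they pass $\lambda(1+\one_{A_j^\pi})\cdot\mu_{G_j}$ to $\mathsf{Reset}_1$, and $\lambda(1+f_j^\pi)\mu_G$ comes back. The net change is the negative of the one displayed. Sum over $(j,\pi)$ and use \eqref{eq:terms}.
\end{proof}

\subsection{The expected cost}
Let $\cost(q)$ be the largest expected cost of $\mathsf{Coin}(q)$, of $\mathsf T_q^\pm$ on input $\mu_G$, and of testing $A_q$. Membership in $G$ is kept in an array, whose changes are undone when a call returns. The work outside child calls consists of reading $L$ and the incidence lists of its units, and of sampling its blocks by rejection. Let $\loc(q)$ bound this work. The constructions above, Lemmas~\ref{lem:transport} and~\ref{lem:kernel}, and Wald's identity give an absolute constant $C\ge1$ with
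\begin{equation}\label{eq:cost}
\cost(q)\le\loc(q)+C\sum_j\Bigl(w_j\cost(q_j^0)+\sum_{\pi\in P_j}\nu(\pi)\cost(q_j^\pi)\Bigr).
\end{equation}
This holds for every choice of signs.

\begin{proposition}\label{prop:cost}
Let $F\subseteq\C$, $a\in\C\setminus F$, and $q=(F,(a),\emptyset)$. Averaged over the signs of the good literals,
\[
\E\cost(q)\le\poly(k,D)\,e^{O(kY_a/D)}.
\]
\end{proposition}
\begin{proof}
We first eliminate the drop terms. A drop keeps $G$ and $\tau$ and shortens the list, so it is never followed by a release. It consumes weight at least $1$. Hence at most $\sum_{c<b}w_c$ drops precede the trigger $b$, where the sum runs over the clauses before $b$ in $L$. For a request that is not a release, \eqref{eq:cost} unrolls to
\[
\cost(q)\le|L|\loc(q)\prod_{c\in L}C^{w_c}+C\sum_{b\in L}\prod_{c<b}C^{w_c}\Bigl(w_b\cost(q_b^0)+\sum_{\pi\in P_b}\nu(\pi)\cost(q_b^\pi)\Bigr).
\]

The \emph{shape} of a request is $(G,L,\Lambda)$. Whether a request is a release depends only on its shape. The same is true of the two shapes of the children of its release term, or of any trigger $b\in L$. Let $\Theta$ be the maximum of $\E\cost$ over all fixed $\tau$ of a given shape.

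For fixed $\tau$ and $\pi$, (N1) gives $\E w_b\le p_*$ and $\Pr[\pi\in P_b]\le p_*$. For small $c_1$ we also have $\E C^{w_c}\le1+Cp_*\le e^{1/D}$. The children of the trigger $b$ contain neither $b$ nor any clause before it. Their costs are therefore independent of the signs of those clauses. If $i(b)$ is the position of $b$ in $L$, we get
\[
\Theta\le|L|\,e^{|L|/D}\loc+Cp_*\sum_{b\in L}e^{i(b)/D}\bigl(\Theta_b^0+\Theta_b^1\bigr),
\]
where $\Theta_b^0,\Theta_b^1$ belong to the two child shapes. For a release, $\Theta\le\loc+C(\Theta^0+\Theta^1)$. These recursions involve no randomness. We unroll them from the root.

Consider a branch with $t$ triggers. Let $U$ consist of the variables of $a$ and of the triggered clauses, together with every block met by a clause that appears in a list on the branch. A clause enters a list only by meeting a unit already placed in $U$. So, by induction, $U$ is connected and every listed clause meets it. By (N3),
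\[
I(U)\le N_t:=\lceil2D(t+1)+7kY_a\rceil.
\]
A clause enters a list at most once on a branch, because it then leaves $G$ for good. This has three consequences.
\begin{itemize}
\item There are at most $N_t/D$ releases.
\item The positions of the triggers and the length of the last list sum to at most $N_t$. So the positions can be chosen in at most $\binom{N_t}t\le D^te^{N_t/D}$ ways.
\item The choices between the two child shapes form a binary string of length at most $t+N_t/D$. The positions and this string determine the branch.
\end{itemize}
By (N2), sampling a block of $U$ takes at most $(1-2^{4-k})^{-N_t}\le e^{N_t/D}$ trials in expectation. So on this branch $\loc\le\poly(k,D,N_t)e^{N_t/D}\le\poly(k,D)e^{2N_t/D}$. Multiplying these bounds gives, for an absolute constant $C'$,
\[
\E\cost(q)\le\poly(k,D)\sum_{t\ge0}(C'p_*D)^te^{C'N_t/D}.
\]
For small $c_1$, the terms decrease geometrically with ratio at most $1/2$. The claim follows.
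\end{proof}

\section{Putting All Together: The Complete Samplers}\label{sec:together}

Order the constraints as $a_1,a_2,\dots$, and put $F_j=\{a_1,\dots,a_j\}$.

\subsection{The polynomial-time sampler}
Fix $F$ and $a\notin F$. Let $t,r,M,R$ be as in Proposition~\ref{prop:decay}. Let $\mathcal X$ be the union of the sets $\Good(F\setminus N[S])$ over all connected $S\ni a$ with $|S|\le r$. There are at most $(eD)^r$ such sets $S$, and membership in $\mathcal X$ is tested by enumerating them. By \eqref{eq:ratio},
\[
\nu(\mathcal X)\le(4eD)^rZ_{F+a}.
\]
Let $\mathsf K$ be the Metropolis kernel that resamples a uniformly chosen variable from $\nu$ and accepts if the result lies in $\mathcal X$. It is reversible with respect to $\nu$ restricted to $\mathcal X$.

\begin{definition}[Insertion]
Let $0<\beta,\eta\le1/4$. Starting from $X$, repeat the following round. With probability $\beta$, report failure. With probability $\eta$, return $X$ if it satisfies $F+a$, and otherwise do nothing. With the remaining probability, apply $\mathsf K$.
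\end{definition}

\begin{lemma}\label{lem:insert}
Insertion takes at most $1/\beta$ rounds in expectation. If $X\sim\mu_F$, the total variation distance between its output and $\mu_{F+a}$ is at most
\[
R+M^t\sqrt{n\eta}+\beta(4eD)^r/\eta.
\]
\end{lemma}
\begin{proof}
The first claim is clear. Fix $Y\subseteq\Good(F+a)$. For $\sigma\in\mathcal X$, let $g(\sigma)$ be the probability that insertion from $\sigma$ returns an element of $Y$. Put $g=0$ elsewhere. Conditioning on the first round gives, on $\mathcal X$,
\[
(\beta+\eta\one_{F+a})g+(1-\beta-\eta)(g-\mathsf Kg)=\eta\one_Y.
\]
Integrating against $\nu$ yields
\[
\mu_{F+a}(Y)-\mu_{F+a}(g)=\frac{\beta\,\nu(g)}{\eta Z_{F+a}}\le\frac{\beta(4eD)^r}\eta.
\]
Multiplying by $g$ before integrating yields
\[
\mathcal E:=\nu\bigl(\one_{\mathcal X}\,g\,(g-\mathsf Kg)\bigr)\le2\eta\,\nu\bigl(\one_Y\,g(1-g)\bigr)\le\eta Z_{F+a}.
\]
Let $(G,W)$ be $r$-admissible. Then $\Good(G)\subseteq\mathcal X$, and this set is closed under resampling any variable of $W$. By \eqref{eq:es} and the usual formula for the Dirichlet form $\mathcal E$,
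\[
\nu\bigl(\one_G(g-\nu_Wg)^2\bigr)\le\sum_{v\in W}\nu\bigl(\one_G(g-\nu_{\{v\}}g)^2\bigr)\le n\mathcal E\le n\eta Z_G.
\]
So $g$ is $(r,\sqrt{n\eta})$-flat. The output lies in $Y$ with probability $\mu_F(g)$. Apply Proposition~\ref{prop:decay} and take the supremum over $Y$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:sharp} and~\ref{thm:entropy}(a)]
Draw $X\sim\nu$ and insert $a_1,\dots,a_m$ in order. Put $\xi=\eps/(100m)$. Let $t\ge1$ be least with $m\,0.9^t\le\xi\delta/3$, and set
\[
\eta=\frac1n\Bigl(\frac{\xi}{3mM^t}\Bigr)^2,\qquad\beta=\frac{\xi\eta}{3m(4eD)^r}.
\]
By Markov's inequality, the $m$ remainders $R$ sum to at most $\xi/3$ with probability at least $1-\delta$ over the constraints. Total variation errors add over the insertions. On this event, Lemma~\ref{lem:insert} shows that the assignment after $j$ insertions is within distance $\xi$ of $\mu_{F_j}$, for every $j$. As $t=O(\log(m/(\eps\delta)))$, the running time is as stated.

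For counting, write $Z=\prod_j(1-\mu_{F_{j-1}}(B_{a_j}))$. Every factor is at least $1/2$, by Lemma~\ref{lem:lll}. Polynomially many independent runs of the sampler estimate all factors within $2\xi$, with probability at least $3/4$. The product of these estimates is within a factor $1\pm\eps$ of $Z$.
\end{proof}

\subsection{The linear-time sampler}
\begin{proof}[Proof of Theorem~\ref{thm:linear}]
In part (a), use the partition with no blocks. In part (b), compute the partition of Section~\ref{sec:structure}, and restrict to the event of Proposition~\ref{prop:nice}. This event does not depend on the signs. In both parts $p_*D\le c_1$ if $c_0$ is small and $k_0$ is large.

Draw $X\sim\nu$. For each non-core clause $a_j$ in order, apply $\mathsf{Enforce}$ to the request $(F_{j-1},(a_j),\emptyset)$. Its probability $f_q$ is at least $0.9$ by \eqref{eq:marginal}. By Lemma~\ref{lem:transport}, this step sends $\mu_{F_{j-1}}$ exactly to $\mu_{F_j}$, at expected cost $O(\cost(q))$. The final assignment is an exactly uniform solution, for all signs.

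By Proposition~\ref{prop:cost}, the total cost averaged over the signs is at most
\[
O(n)+\poly(k,D)\sum_ae^{O(kY_a/D)},
\]
where the sum runs over all clauses. This bound also covers the initial sampling of the blocks: apply (N2), and (N3) with $t=1$, to a clause meeting each block. Part (a) follows, since there $Y_a=0$.

In part (b), $k/D=1/(3d)\le k^{-5}$. For large $k$, each summand is at most $e^{Y_a/2}$, whose mean is at most $2$ by Lemma~\ref{lem:degree}. Also $D\le\poly(k,\alpha+1)$. Markov's inequality over the formula completes the proof.
\end{proof}

\appendix
\section{Supplementary Proofs}\label{sec:hard}

The reduction below replaces vertices by groups of variables, following~\cite{BGGGS19}. Repeated scopes make it robust to the random signs.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}(b)]
Maximum independent set is APX-complete on graphs of maximum degree three~\cite{AK00}. Hence there is $\gamma>0$ such that it is NP-hard to approximate the independence number $i^*$ of such an $N$-vertex graph within $\gamma N$. Fix a constant $C_1$ with $(e^{C_1}-1)^\gamma\ge64$. Put
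\[
y=2^{-(k-h)/2}\le\tfrac12,\qquad J=\lceil C_1/y\rceil,\qquad\lambda=(1-y)^{-J}-1,\qquad C_2=\lceil2C_1+1\rceil.
\]
Then $e^{C_1}-1\le\lambda\le e^{C_2}$.

Give each vertex $J$ groups of $k/2$ variables. The \emph{head} of a group is its first $(k-h)/2$ variables. For each edge and each pair of groups at its two ends, place $C_22^h$ clauses on the union of the two groups. Head literals are positive, and the other $h$ literals have fair random signs. The dependency degree is at most $6JC_22^h\le C2^{(k+h)/2}$.

Call a group \emph{active} if its head is all false, and a vertex \emph{occupied} if it has an active group. A uniform assignment has occupied set $S$ with probability $(1-y)^{JN}\lambda^{|S|}$. Let $Z'(S)$ be the probability of having occupied set $S$ and satisfying the formula, divided by $(1-y)^{JN}$. Put $Z'=\sum_SZ'(S)$.

If $S$ is independent, every clause has an inactive group and is satisfied. So $Z'\ge\lambda^{i^*}$ always. In general, let $e(S)$ be the number of edges inside $S$. Each such edge has a pair of active groups. A fixed assignment satisfies the clauses on that pair with probability $(1-2^{-h})^{C_22^h}\le1/\lambda$, independently over the edges. Therefore
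\[
\E Z'(S)\le\lambda^{|S|-e(S)}\le\lambda^{i^*}.
\]

By Markov's inequality, $\lambda^{i^*}\le Z'\le4^N\lambda^{i^*}$ with probability at least $1-2^{-N}$. Since $\lambda^\gamma\ge64$, an estimate of $Z$ within a factor $2$ then determines $i^*$ within $\gamma N$.

For sampling, the occupied set of a uniform solution satisfies $i^*-\gamma N/2\le|S|-e(S)\le i^*$, except with probability at most $2^N\lambda^{-\gamma N/2}\le4^{-N}$, averaged over the signs. So a sample also determines $i^*$ within $\gamma N$.

Either algorithm therefore approximates $i^*$ with probability at least $0.6$ for large $N$, the reduction drawing the signs itself. Taking the median of independent runs gives $\mathrm{NP}\subseteq\mathrm{BPP}$, and hence $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\end{document}
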